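# Sharp and constructive stability for the Sobolev and Gagliardo–Nirenberg inequalities in every norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove stability with the optimal exponent for the sharp Sobolev, Gagliardo–Nirenberg and logarithmic Sobolev inequalities of Del Pino–Dolbeault and Cordero-Erausquin–Nazaret–Villani. The result holds for every gradient exponent $1<p<\infty$ and every norm on $\mathbb R^n$, and it controls both the function and its gradient. The constant is computable, independent of the norm, and polynomial in the dimension. We also obtain, for every norm, the sharp strong form of the quantitative Wulff inequality and the sharp quantitative Faber–Krahn inequality.

## 1. Introduction

### 1.1 The inequalities

Let $n\ge2$ and let $\|\cdot\|$ be any norm on $\mathbb R^n$, with open unit ball $K$ and dual norm $H$. We assume neither smoothness nor strict convexity. We multiply Lebesgue measure and $\mathcal H^{n-1}$ by the constant that makes $|K|=1$.

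Fix $p,a\in(1,\infty)$ with $\frac1p-\frac1a\le\frac1n$, and let $q$ and $a'$ be the conjugate exponents of $p$ and $a$. Put
$$b=1+\frac aq,\qquad \kappa=\frac1p-\frac1a=1-\frac ba,\qquad \omega=1-n\kappa\ge0,\qquad \mathcal I(u)=\int H(\nabla u)^p .$$
For $\|u\|_a=1$ define
$$Q(u)=\mathcal I(u)^{1/p}\Big(\int|u|^b\Big)^{\omega/(n\kappa)}\quad(\kappa\ne0),\qquad Q(u)=\mathcal I(u)^{1/p}e^{-\frac1n\int|u|^p\log|u|^p}\quad(\kappa=0),$$
and extend $Q$ by $Q(cu)=Q(u)$. When $\omega=0$ the second factor is omitted. We call $u$ *admissible* if the integrals involved converge absolutely. Let
$$G(r)=\big(1+\kappa a r^q/q\big)_+^{-1/\kappa}\quad\big(G(r)=e^{-ar^q/q}\text{ if }\kappa=0\big),\qquad v(x)=G(\|x\|)^{1/a}.$$
The sharp inequality is
$$\delta(u):=Q(u)/Q(v)-1\ge0 .$$

- For $\omega=0$ it is the Sobolev inequality.
- For $\kappa=0$ it is the $L^p$ logarithmic Sobolev inequality.
- Otherwise it is the Gagliardo–Nirenberg inequality between $\|H(\nabla u)\|_p$, $\|u\|_a$ and $\|u\|_b$.

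It is due to Aubin and Talenti for the Euclidean Sobolev inequality, to Del Pino and Dolbeault [DD] for the Euclidean family, and to [AFTL, CNV, Ge] for general norms. Let $\mathcal M$ be the set of optimizers $c\,v(\lambda(x-x_0))$ of unit $L^a$ norm, where $c\in\mathbb R$, $\lambda>0$ and $x_0\in\mathbb R^n$.

### 1.2 Previous results

**Euclidean Sobolev inequality.** Stability was proved by Bianchi and Egnell [BE] for $p=2$, and by Cianchi, Fusco, Maggi and Pratelli [CFMP] for $1<p<n$. Figalli and Zhang [FZ] found the optimal exponent $\max\{2,p\}$ for the gradient distance. Effective constants of the optimal order $1/n$ are due to Dolbeault, Esteban, Figalli, Frank and Loss [DEFFL] for $p=2$, and to Zhou and Zou [ZZ] for general $p$. The sharp results rely on spectral analysis of a linearized operator. For a general norm no such operator is available.

**Gagliardo–Nirenberg inequalities.** For $p=2$ and the Euclidean norm, Carlen and Figalli [CF] (for $n=2$, $a=6$) and Seuffert [Se] (for subcritical $a>2$) proved
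$$\inf_{w\in\mathcal M}\big\||u|^a-|w|^a\big\|_1\le C\sqrt{\delta(u)} .$$
Nguyen [Ng] obtained gradient estimates in part of this range. These constants come from compactness, and Seuffert points out the interest of explicit ones. The constants of Bonforte, Dolbeault, Nazaret and Simonov [BDNS] are constructive, but depend on the tail of $u$.

**General norms.** Figalli, Maggi and Pratelli [FMP1, FMP2] settled the case $p=1$. Figalli, van Hintum and Tiba [FHT] deduced sharp stability of the anisotropic logarithmic Sobolev inequality from their $L^1$ stability theorem for the Prékopa–Leindler inequality.

### 1.3 New results

For $w\in\mathcal M$ with centre $x_0$, let $Z_w$ be the vector field parallel to $x-x_0$ with $Z_w\cdot\nabla w=H(\nabla w)^p$, and $Z_w=0$ where $\nabla w=0$. It is a subgradient of $H^p/p$ at $\nabla w$. In the Euclidean case $Z_w=|\nabla w|^{p-2}\nabla w$. The associated Bregman distance between gradients is
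$$\mathcal B(u|w)=\int\Big[\tfrac1pH(\nabla u)^p-\tfrac1pH(\nabla w)^p-Z_w\cdot\nabla(u-w)\Big]\ge0 .$$
Write $u^{\langle s\rangle}=|u|^s\operatorname{sgn}u$, and let $\Theta\ge\max\{p,q,a,a'\}$.

**Theorem 1.** *There are a computable absolute constant $k$ and a computable constant $C(\Theta)$ such that, for every $n\ge2$, every norm, and every admissible real-valued $u$ with $\|u\|_a=1$,*
$$\inf_{w\in\mathcal M}\left\{\big\|u^{\langle a/2\rangle}-w^{\langle a/2\rangle}\big\|_2^2+\frac{\mathcal B(u|w)}{\mathcal I(u)}\right\}\le C(\Theta)\,n^k\,\delta(u).$$

From now on, $A\lesssim B$ means $A\le C(\Theta)n^kB$ with constants of this kind.

**Corollary 2.** *Under the same assumptions:*

1. *For every norm, $\displaystyle\inf_{w\in\mathcal M}\big\||u|^a-|w|^a\big\|_1^2\lesssim\delta(u)$. The exponent $2$ is optimal.*
2. *For the Euclidean norm, $\displaystyle\inf_{w\in\mathcal M}\Big(\frac{\|\nabla u-\nabla w\|_p}{\|\nabla u\|_p}\Big)^{\max\{2,p\}}\lesssim\delta(u)$.*

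To my knowledge, Theorem 1 gives the first sharp stability estimate for the Sobolev inequality in a general norm with $p>1$, and the first for the Del Pino–Dolbeault family with $p\neq2$. For $p=2$ it makes the estimate of [CF, Se] constructive, with no condition on the tail of $u$. The constant is uniform across the logarithmic case and up to the Sobolev endpoint.

Part 1 with $a=p$ overlaps with [FHT], and part 2 with $\omega=0$ recovers [FZ]. I do not obtain the optimal power of $n$, which [DEFFL, ZZ] have in the Euclidean Sobolev case.

The proof yields two further theorems. Let $dP=H(\nu)\,d\mathcal H^{n-1}$ and $P(E)=\int_{\partial^*E}dP$. The Wulff inequality says $P(E)\ge n|E|^{1-1/n}$. Its deficit is $d(E)=P(E)/(n|E|^{1-1/n})-1$.

**Theorem 3.** *There is an absolute constant $C$ such that, for every norm and every set $E$ of finite perimeter with $|E|=1$,*
$$\min_z\int_{E\triangle(z+K)}\Big|1-\frac1{\|x-z\|}\Big|\,dx\le Cn^7d(E).$$
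*Consequently,*
$$\beta(E)^2:=\min_z\frac1n\int_{\partial^*E}\Big(H(\nu)-\nu\cdot\frac{x-z}{\|x-z\|}\Big)d\mathcal H^{n-1}\le Cn^7d(E).$$

Fusco and Julin [FJ] proved $\beta^2\le C(n)d$ in the Euclidean case. Neumayer [Ne1] proved $\beta^{4n/(n+1)}\le C(n)d$ for general surface tensions and conjectured the exponent $2$. That exponent was known for elliptic and for crystalline tensions, with constants depending on the tension [Ne1, DM]. Theorem 3 proves the conjecture for all even surface tensions.

**Theorem 4.** *Let $1\le m<\infty$ and $\vartheta:=\frac1n+\frac1m-\frac1p>0$. Put $\lambda(\Omega)=\inf\{\mathcal I(u):u\in C_c^\infty(\Omega),\ \|u\|_m=1\}$. There is a computable $c(n,p,m)>0$ such that, for every norm and every open $\Omega$ with $|\Omega|=1$,*
$$\lambda(\Omega)/\lambda(K)-1\ge c(n,p,m)\inf_z|\Omega\triangle(z+K)|^2 .$$

For the Euclidean norm, the exponent $2$ is due to Brasco, De Philippis and Velichkov [BDV] for $p=2$, and to Fusco and Zhang [FuZ] for general $p$. Guerra, Machado and Ramos [GMR] obtained a computable constant for the Euclidean Laplacian.

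### 1.4 Method

Small deficit forces most level sets $E_r$ of $u$, indexed by $|E_r|=r^n$, to be almost isoperimetric. The difficulty is to align their centres without losing a power of $\delta$.

We do this by applying the Wulff inequality to $E_r\cap rK$ and $E_r\cup rK$. This gives a two-sided differential inequality for the asymmetry of $E_r$ about a *fixed* centre (Proposition 6). Theorem 3 upgrades that $L^1$ information to $L^2$ information. The radial profile is controlled by the one-dimensional transport argument of [CNV], as in [CFMP]. The Euler–Lagrange equation of $v$ then controls the tails and the gradient.

Passing asymmetry from one level set to another goes back to Hansen and Nadirashvili [HN]. Deducing gradient stability from stability of the function is in the spirit of [Ne2].

## 2. The strong Wulff inequality

In this section $C$ denotes absolute constants. Steps 1 and 2 below adapt [FMP1]. The improvement comes from applying the resulting $L^1$ inequality to a truncated square, as in Cheeger's inequality.

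**Proof of Theorem 3.** The first integral equals $\int_K\|x\|^{-1}-\int_E\|x-z\|^{-1}$. Since $\operatorname{div}(x/\|x\|)=(n-1)/\|x\|$, the expression defining $\beta^2$ equals $d(E)$ plus $\frac{n-1}n$ times that integral. So it suffices to prove the first claim.

By rearrangement,
$$\int_A\|x\|^{-1}dx\le2|A|^{1-1/n}.\tag{1}$$
Hence the integral is at most $2$, attains its minimum in $z$, and is continuous under $L^1$ convergence of $E$, uniformly in $z$. We may therefore assume that $E$ is bounded, open and smooth, and that $n^7d$ is small, where $d=d(E)$. By John's theorem, choose coordinates with $\|x\|\le|x|\le\sqrt n\|x\|$.

*Step 1: a Poincaré and trace inequality with an error term.* Let $A\subset E$ have finite perimeter and volume $m\le\frac12$. Put $\Sigma=P(A;E)$ and $\Sigma'=P(A;\partial E)$. The Wulff inequality for $A$ and for $E\setminus A$ gives
$$\Sigma+\Sigma'\ge nm^{1-1/n},\qquad n(1+d)-\Sigma'+\Sigma\ge n(1-m).$$
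Add these and use $n(1-2^{-1/n})\ge\frac12$. Then insert the result into the second inequality. We obtain
$$m^{1-1/n}\le4\Sigma+2nd,\qquad m+\Sigma'\le7n(\Sigma+nd).\tag{2}$$
The same argument applies with $K$ in place of $E$ and $d=0$.

Let $0\le f\le1$ be Lipschitz with $|E\cap\{f>0\}|\le\frac12$. By (2) and the coarea formula,
$$\int_Ef+\int_{\partial E}f\,dP\le7n\int_EH(\nabla f)+7n^2d.\tag{3}$$

*Step 2: transport.* By the theorems of Brenier and McCann [Br, Mc], there is a convex function on $\mathbb R^n$ whose gradient $T$ takes values in $\overline K$ and pushes $1_E\,dx$ to $1_K\,dx$. The absolutely continuous part of $DT$ has determinant $1$ a.e. in $E$.

Let $T_\epsilon$ be a mollification of $T$. It takes values in $\overline K$. The matrices $DT_\epsilon$ are symmetric and nonnegative, and they converge a.e. to the absolutely continuous part of $DT$.

For a symmetric matrix $B\ge0$ put $\Psi(B)=\min\{s,s^2\}$, where $s=\|B-\mathrm{Id}\|_{\rm op}$. Always $\operatorname{tr}B-\frac14\Psi(B)\ge-1$. If $\det B=1$, then in terms of the eigenvalues
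$$\operatorname{tr}B-n=\sum_i(\lambda_i-1-\log\lambda_i)\ge\tfrac14\Psi(B).$$
Since $\int_E\operatorname{tr}DT_\epsilon\le\int_{\partial E}\|T_\epsilon\|\,dP$, Fatou's lemma gives
$$\frac14\int_E\Psi(DT_\epsilon)+\int_{\partial E}(1-\|T_\epsilon\|)\,dP\le nd+o(1).\tag{4}$$

*Step 3: squaring.* Let $z_\epsilon$ be the vector of medians on $E$ of the coordinates of $x-T_\epsilon$. Apply (3) to the $2n$ functions $f=\min\{1,h_+^2\}$, where $h=\pm(x-z_\epsilon-T_\epsilon)_i$. They satisfy
$$7nH(\nabla f)\le14n^{3/2}\sqrt f\,\|DT_\epsilon-\mathrm{Id}\|_{\rm op}\le\tfrac12f+98n^3\Psi(DT_\epsilon).$$
Absorb $\frac12\int_E f$, sum, and use (4). The integrals of $\min\{1,\|x-z_\epsilon-T_\epsilon\|^2\}$ over $E$ and over $\partial E$ are then at most $Cn^5d+o(1)$.

Along a subsequence $z_\epsilon\to z$, and we translate so that $z=0$. Using the boundary term in (4), we get
$$\int_E\min\{1,\|x-T\|^2\}+\int_{\partial E}\min\{1,(\|x\|-1)^2\}\,dP\le D:=Cn^5d.\tag{5}$$

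*Step 4: away from $\partial K$.* Let $\eta=1/(16n)$ and $K'=(1-\eta)K$. By (5),
$$|E\setminus(1+\eta)K|\le D/\eta^2,\qquad|E\cap K'|\ge(1-2\eta)^n-D/\eta^2\ge\tfrac12 .$$
Apply the first inequality of (2), rescaled, to the subset $K'\setminus E$ of $K'$. It gives
$$|K'\setminus E|^{1-1/n}\le4P(E;K')\le4D/\eta^2 .$$
Thus the part of $E\triangle K$ where $|\|x\|-1|>\eta$ has measure at most $5D/\eta^2$. By (1), it contributes at most $9D/\eta^2$ to our integral.

*Step 5: near $\partial K$.* Let $\chi(r)=(r-1)^2$ for $|r-1|\le\eta$, let $\chi$ decrease linearly to $0$ at $|r-1|=2\eta$, and let it vanish beyond. On its support, $\frac12\le r^{1-n}\le2$.

With $r=\|x\|$, the field $Y=\chi(r)r^{-n}x$ has divergence $\chi'(r)r^{1-n}$ and vanishes on $\partial K$. Hence
$$\int_{E\setminus K}\operatorname{div}Y-\int_{K\setminus E}\operatorname{div}Y=\int_{\partial E}Y\cdot\nu\,d\mathcal H^{n-1}\le2D .$$
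Together with Step 4, this gives
$$\int_{(E\triangle K)\cap\{|r-1|\le\eta\}}|r-1|\le2D+10D/\eta .$$
The whole integral is therefore at most $Cn^2D\le Cn^7d$. ∎

For $|E|=1$ define
$$\alpha(E)=|K\setminus E|,\qquad S(E)=\int_{E\triangle K}\theta\le2,\qquad\text{where }\theta(x)=\min\{1,|\|x\|-1|\}.$$

**Corollary 5.** *Some translate of $E$ satisfies $\alpha(E-z)^2\lesssim\min\{1,d(E)\}$. Without translating,*
$$S(E)\lesssim\min\{1,d(E)\}+\alpha(E)^2 .$$

*Proof.* Since $\theta\le2|1-1/\|x\||$, Theorem 3 gives $z$ with $S(E-z)\lesssim d(E)$. For any set of volume $1$ we have $\alpha\le ns+S/s$ for $0<s\le1$, so $\alpha^2\le4nS$. This proves the first claim.

Let $\zeta=\min\{1,\|z\|\}$. Chords of $K$ have $\|\cdot\|$-length at most $2$, so
$$\zeta\le|K\triangle(z+K)|\le2\alpha(E)+2\alpha(E-z).$$
Moreover $\theta(x)\le\theta(x-z)+\zeta$ everywhere, and $\theta\le\zeta$ on $K\triangle(z+K)$. Therefore
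$$S(E)\le S(E-z)+2\zeta\,\alpha(E-z)+\zeta\,|K\triangle(z+K)|,$$
which gives the second claim. ∎

## 3. Aligning the level sets

Call $u\not\equiv0$ *simple* if it is continuous, compactly supported and piecewise affine, with $\nabla u\ne0$ a.e. on $\{u\neq0\}$. Every admissible function can be approximated by simple ones, with convergence of the functions in $L^a$, of the gradients in $L^p$, and of $Q$. To see this, truncate, cut off, mollify, interpolate on a triangulation, and perturb the nonzero nodal values so that they are distinct.

Let $u\ge0$ be simple, with $|\{u>0\}|=r_u^n$. Its distribution function is continuous, strictly decreasing and piecewise polynomial on $[0,\max u]$. So there is a continuous decreasing function $U$ on $[0,r_u]$ such that
$$E_r=\{u>U(r)\}\quad\text{has volume }r^n .$$
Outside a finite exceptional set, $U$ is smooth and $U'<0$. Put $U=0$ beyond $r_u$.

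Define $\rho=U^{-1}\circ u$ on $\{u>0\}$. Extend $\rho$ measurably to $\mathbb R^n$, with values at least $r_u$ on $\{u=0\}$, so that $E_r:=\{\rho<r\}$ has volume $r^n$ for all $r$. Thus $u=U(\rho)$, and $\rho$ has the same distribution as $\|x\|$.

On $\{u>0\}$ put $X=H(\nabla\rho)$. By the coarea formula, for a.e. $r<r_u$,
$$\langle f\rangle_r=\frac1{nr^{n-1}}\int_{\partial E_r}\frac fX\,dP$$
is an average with respect to a probability measure. Also $\langle X\rangle_r=1+d(E_r)\ge1$. Define
$$\varepsilon(r)=1-\langle X^p\rangle_r^{\,1-q}\in[0,1),\qquad j(r)=\min\{1,\langle(X-1)_+\rangle_r\}.$$
Then
$$\mathcal I(u)=\int_0^{r_u}|U'|^p(1-\varepsilon)^{1-p}\,d(r^n).\tag{6}$$
Average the elementary inequality $X^p-1\ge p(X-1)+c_p\min\{(X-1)_+,(X-1)_+^2\}$ and use Cauchy–Schwarz. This gives
$$\min\{1,d(E_r)\}+j(r)^2\le C(p)\,\varepsilon(r).\tag{7}$$

**Proposition 6.** *Choose any origin, and put $\alpha(r)=\alpha(E_r/r)$. For $0<r<r'\le r_u$,*
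$$\alpha(r')\le\alpha(r)+n\int_r^{r'}j(s)\frac{ds}s,\qquad r\alpha(r)\le2r'\alpha(r')+2n\int_r^{r'}j(s)\,ds .$$

*Proof.* Let $\sigma$ be either $\max\{\rho,\|x\|\}$ or $\min\{\rho,\|x\|\}$. Its sublevel set $D_r$ is $E_r\cap rK$ or $E_r\cup rK$. The volume of $D_r$ is $r^nf(r)$, with $f=1-\alpha$ or $f=1+\alpha$ respectively. This volume is nondecreasing and Lipschitz on $[0,r_u]$.

Suppose $[r,r']\subset(0,r_u)$ contains no exceptional value. Then $\sigma$ is locally Lipschitz on $\{r<\sigma<r'\}$. Since $H(\nabla\|x\|)=1$ a.e., on that set we have
$$H(\nabla\sigma)\le1+(X-1)_+1_{\{\sigma=\rho\}}.$$
The Wulff inequality and the coarea formula give
$$\int_r^{r'}n|D_s|^{1-1/n}ds\le\int_{D_{r'}\setminus D_r}H(\nabla\sigma)\le|D_{r'}|-|D_r|+\int_{E_{r'}\setminus E_r}(X-1)_+ .$$
Differentiating, we obtain for a.e. $r$
$$f+\frac rnf'\ge f^{1-1/n}-\max\{1,f\}\,j .$$
Where $j=1$, this simply follows from the monotonicity of $|D_r|$.

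For $f=1-\alpha$ we have $f^{1-1/n}\ge f$, so $r\alpha'\le nj$. For $f=1+\alpha$ we use $f^{-1/n}\ge1-\frac1n\log f$ and get $(r\log f)'\ge-nj$. Integrate both inequalities and use $\alpha/2\le\log(1+\alpha)\le\alpha$. ∎

## 4. Proof of Theorem 4

Here $C$ may depend on $n,p,m$. Let $u\ge0$ be simple and supported in $\Omega$, with $\|u\|_m=1$ and $\mathcal I(u)=(1+\delta)\lambda(K)$. We may assume $\delta\le1$. It suffices to prove $|K\setminus\Omega|\le C\sqrt\delta$ for some choice of origin.

Put $\varepsilon=1$ on $(r_u,1)$. Let $r_0^n=1-\eta$ with $\eta\le\frac12$. By (6) and Hölder's inequality, $U(r_0)\le\eta^{1/q}(2\lambda(K))^{1/p}$. The test function $1-\|x\|$ bounds $\lambda(K)$ independently of the norm. So we can fix a computable $\eta$ for which $U(r_0)^m\le\min\{1,m\vartheta/2\}$.

Let $\sigma=\int_{r_0}^1\varepsilon\,d(r^n)$. Define $\tilde r=r$ for $r\le r_0$, and $d(\tilde r^n)=(1-\varepsilon)\,d(r^n)$ for $r>r_0$. Put $\tilde U(\tilde r)=U(r)$ and $\tilde u=\tilde U(\|x\|)$.

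Since $\tilde r\le r$, formula (6) gives $\mathcal I(\tilde u)\le\mathcal I(u)$. The function $\tilde u$ vanishes outside a dilate of $K$ of volume $1-\sigma$, and
$$\int\tilde u^m\ge1-U(r_0)^m\sigma\ge(1-\sigma)^{m\vartheta/2}.$$
By scaling, $\lambda$ of that dilate is $(1-\sigma)^{-p\vartheta}\lambda(K)$. Hence $1+\delta\ge(1-\sigma)^{-p\vartheta/2}$, and so $\sigma\le2\delta/(p\vartheta)$.

If $\sigma>\eta/2$, then $\delta$ is bounded below and we are done. Otherwise $1-r_u^n\le\sigma$, and some $r\in(r_0,r_u)$ has $\varepsilon(r)\le2\sigma/\eta$. By (7) and Corollary 5, choose the origin so that $\alpha(r)\le C\sqrt\sigma$. Proposition 6, (7) and Cauchy–Schwarz give $\alpha(r_u)\le C\sqrt\sigma$. Finally,
$$|K\setminus\Omega|\le\sigma+\alpha(r_u)\le C\sqrt\delta .\qquad∎$$

## 5. Proof of Theorem 1

Until §5.6 we assume $\kappa\ne0$, and we put $N=1/\kappa$ and $M=\int v^a$. Constants $c,C$ depend only on $\Theta$. We will use
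$$|\kappa|<1,\qquad 0\le\omega\le n+1,\qquad \kappa+1/q=1/a' .$$

### 5.1 The optimizer

We have $H(\nabla v)^p=\|x\|^qv^a$ and $Z_v=-v^{b-1}x$. Integration by parts gives $n\int v^b=b\,\mathcal I(v)$. The formula for $G$ gives $\int v^b=M+\kappa a\,\mathcal I(v)/q$. Hence
$$\mathcal I(v)=\frac nb\int v^b=\frac{nM}{1+a\omega/q},\qquad\text{so}\qquad M\lesssim\mathcal I(v)\le nM.\tag{8}$$

We use the logarithmic radius $t$. On the set where $g(t):=G(e^t)$ is positive, define
$$\ell=-g'/g,\qquad\gamma=ne^{nt}g/M,\qquad\gamma_1=\gamma\min\{1,\ell/n\}.$$
Then $\gamma$ is a probability density, $\ell$ is increasing, and
$$\ell=ae^{qt}g^\kappa=qN(1-g^\kappa),\qquad(\log\ell)'=q-\kappa\ell,\qquad(\log\gamma)'=n-\ell.\tag{9}$$
Let $t_*$ be the maximum point of $\gamma$, so that $\ell(t_*)=n$.

**Lemma 7.** *Let $f=\gamma$, or let $f=e^{-2t}\gamma_1$ restricted to $t\le t_*$. The integral of $f$ over the tail beyond $t$, on the side away from $t_*$, is at most $Cf(t)$. If $I\ni t_*$ is an interval in the domain of $f$ and $\xi(t_*)=0$, then*
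$$\sup_If\xi^2+\int_If\xi^2\le C\int_If\,(\xi')^2.\tag{10}$$

*Proof.* Put $c_0=(q-1)/2$. As long as $\ell\le n(q+1)/2$, we have $(\log\ell)'\ge c_0$. Thus
$$\ell\le ne^{c_0(t-t_*)}\quad(t\le t_*),\qquad \ell\ge n\min\Big\{e^{c_0(t-t_*)},\frac{q+1}2\Big\}\quad(t\ge t_*).$$
For $t<t_*$ this gives
$$\big(\log(e^{-2t}\gamma_1)\big)'=n+q-2-(1+\kappa)\ell\ge n-1-(n+1)e^{c_0(t-t_*)} .$$
The right side is at least $-2$, and it is at least $\frac12$ once $e^{c_0(t-t_*)}\le\frac16$.

For both choices of $f$ it follows that $f(t)\le Ce^{-2c|t-t'|}f(t')$ whenever $t'$ lies between $t_*$ and $t$. This gives the tail bound. It also gives
$$\sqrt f\,|\xi|\le Ce^{-c|\cdot|}*\big(\sqrt f\,|\xi'|1_I\big)\quad\text{on }I,$$
and (10) follows from Young's convolution inequality. ∎

Next we separate a bulk region from the tail. Let $L_0=2a'(n+q)$. Let $g_0$ be the value of $g$ where $\ell=L_0$, and put $g_0=0$ if $\ell<L_0$ everywhere. Define $t_1,t_2$ by
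$$g(t_1)=g_0/4,\qquad g(t_2)=g_0/16,$$
with $t_1=t_2=\infty$ if $g_0=0$.

By (9), $\ell\le50(L_0+q)$ wherever $g\ge g_0/50$. Put
$$L=n+q+100(L_0+q)\lesssim1,\qquad\eta=1/(10L).$$
For $t\le t_2+\eta$ we then have $n+q+2\ell\le L$. On this half-line the logarithmic derivatives of $g,\gamma,\gamma_1$ are bounded by $L$ in absolute value, and
$$g^{-\kappa}\gtrsim1,\qquad\gamma_1\lesssim e^{qt}\gamma,\qquad\ell\gamma\lesssim\gamma_1.\tag{11}$$
Also $t_*+\eta\le t_2$. Since $\int\gamma=1$, the tail bound and the bound on $(\log\gamma)'$ give $1\lesssim\gamma(t_*)\lesssim1$.

### 5.2 Decomposing the deficit

Let $u\ge0$ be simple, with $\int u^a=M$. Put
$$\Delta(u)=\frac{\mathcal I(u)-\mathcal I(v)}p+\frac{N-n}b\int(u^b-v^b).$$
Define the increasing $C^1$ function $\tau(t)$ by
$$\int_{E_{e^{\tau(t)}}}u^a=\int_{e^tK}v^a .$$
Put $y=1/\tau'$ and define $z(t)$ by $e^{nz}=U(e^\tau)^a/g(t)$. Differentiating the definition of $\tau$ gives
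$$e^{nz}=y\,e^{n(t-\tau)}.\tag{12}$$
We need the two nonnegative functions
$$A(y)=y^{1-1/n}+(n-1)y^{-1/n}-n,\qquad\Gamma(z)=\omega\int_0^ze^{-n\kappa s}(e^s-1)\,ds .$$

**Lemma 8.** *We have*
$$\frac{\Delta(u)}M\ge\int\Big[\frac1q\,\varepsilon(e^\tau)e^{qt}+\frac1b\big(e^{\omega z}A(y)+n\Gamma(z)\big)g^{-\kappa}\Big]\gamma\,dt.\tag{13}$$
*Moreover, for every constant $\sigma\in[0,1)$,*
$$\Delta(u)+\tfrac1p\big((1-\sigma)^{1-p}-1\big)\mathcal I(u)\ge\tfrac\sigma q\,\mathcal I(v).\tag{14}$$

*Proof.* Regard $s=e^t$ as a function of $r=e^\tau$. Young's inequality gives
$$\tfrac1p|U'|^p(1-\varepsilon)^{1-p}+\tfrac1q(1-\varepsilon)s^qU^a\ge s\,U^{b-1}|U'| .$$
Integrate against $d(r^n)$, using (6) and $U^a\,d(r^n)=M\gamma\,dt$. The left side becomes
$$\tfrac1p\mathcal I(u)+\tfrac1q\mathcal I(v)-\tfrac Mq\int\varepsilon(e^\tau)e^{qt}\gamma\,dt .$$
By Fubini's theorem and (12), the right side becomes
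$$\frac nb\int U^b\,d(sr^{n-1})=\frac Mb\int e^{\omega z}\big(n+A(y)\big)g^{-\kappa}\gamma\,dt .$$
Now (13) follows from (8) and the identities
$$\int u^b=M\!\int e^{-n\kappa z}g^{-\kappa}\gamma\,dt,\qquad\int v^b=M\!\int g^{-\kappa}\gamma\,dt,\qquad ne^{\omega z}+(N-n)e^{-n\kappa z}-N=n\Gamma(z).$$
For (14), repeat the argument with $\sigma$ in place of $\varepsilon$, and use $\int|U'|^pd(r^n)\le\mathcal I(u)$. ∎

We have $A(y)\ge c\min\{1,\log^2y\}$ and $\Gamma(z)\ge c\,\omega\min\{z^2,n^{-2}\}$. If $\omega z\le-1$, then also
$$\Gamma(z)\ge\omega\int_0^{1/\omega}e^{-\omega s}s\,ds\gtrsim1 .$$
Consequently, for all $y>0$ and $z\in\mathbb R$,
$$e^{\omega z}A(y)+n\Gamma(z)\gtrsim\min\{1,\log^2y\}+\omega\min\{1,z^2\}.$$

Fix $\delta>0$ with $\delta(u)\le\delta\le\delta_0$. Here $\delta_0$ is small enough for the finitely many steps below, and $1/\delta_0\lesssim1$.

If $\omega>0$, dilate $u$, preserving $\int u^a$, so that $\int u^b=\int v^b$. Whether or not $\omega>0$, we then have $\mathcal I(u)\le(1+\delta)^p\mathcal I(v)$ and $\Delta(u)\lesssim\delta M$. By (11) and (13),
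$$\int_{-\infty}^{t_2+\eta}\Big[\varepsilon(e^\tau)\gamma_1+\big(\min\{1,\log^2y\}+\omega\min\{1,z^2\}\big)\gamma\Big]dt\lesssim\delta.\tag{15}$$

### 5.3 The radial profile

We have $y\gamma=ne^{n\tau}U(e^\tau)^a/M$, and $U$ is decreasing. Hence $(y\gamma)'\le n\gamma$, and so $y'\le L(1+y)$ for $t\le t_2+\eta$.

Let $t\le t_2$. If $y(t)\le\frac12$, then $y\le\frac34$ on $[t,t+\eta]$. If $y(t)\ge2$, then $y\ge\frac32$ on $[t-\eta,t]$. In either case (15) forces $\gamma(t)\lesssim\delta$. Therefore, for a large enough $\Lambda\lesssim1$,
$$\tfrac12\le y\le2\quad\text{on}\quad I=[t_-,t_+]:=\{t\le t_2:\gamma(t)\ge\Lambda\delta\}.$$
For small $\delta_0$, the interval $I$ contains $[t_*-\eta,t_*+\eta]$.

Put $\mu=\tau(t_*)-t_*$ and $\xi=\tau-t-\mu$. Since $\xi'=1/y-1$, estimates (10) and (15) give
$$\sup_I\gamma\xi^2+\int_I(\xi^2+\log^2y)\,\gamma\,dt\lesssim\delta,\tag{16}$$
with a constant independent of $\Lambda$. After enlarging $\Lambda$, we thus have $|\xi|\le\eta$ on $I$. By (12), $z=\frac1n\log y-\xi-\mu$, so (15) and (16) also give
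$$\omega\min\{1,\mu^2\}\lesssim\delta.\tag{17}$$

Now replace $u$ by $e^{n\mu/a}u(e^\mu x)$. This leaves $y$ and $\varepsilon(e^\tau)$ unchanged, and makes $\tau=t+\xi$. After this change,
$$\mathcal I(u)\le e^{p\omega\mu}(1+\delta)^p\mathcal I(v),\qquad\text{and}\qquad\int u^b=e^{-n\kappa\mu}\int v^b\ \text{ if }\omega>0.\tag{18}$$
Let $I'=\tau(I)$, which contains $[t_*-\eta/2,t_*]$. Changing variables in (15) gives
$$\int_{I'}\varepsilon(e^t)\,\gamma_1\,dt\lesssim\delta.\tag{19}$$

By (12), on $I$ we have
$$\Big|\log\frac{U(e^\tau)^a}{g(\tau)}\Big|\le|\log y|+L|\xi|\le\log2+\tfrac1{10}.$$
So by (16), the integral of $(U^{a/2}-G^{1/2})^2\,d(r^n)$ over $\{\log r\in I'\}$ is $\lesssim\delta M$.

To the left of $I'$, both $U^a$ and $G$ have mass $\lesssim\delta M$. This follows from the tail bound in Lemma 7, since $\gamma(t_-)=\Lambda\delta$ and $|\xi(t_-)|\le\eta$. The same holds to the right of $I'$ if $t_+<t_2$. If $t_+=t_2$, then $U^a$ and $G$ are both at most $2e^{1/5}g_0/16<g_0/4$ to the right of $I'$.

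Define
$$\psi(s)=\max\{s^{a/2},\sqrt{g_0}/2\},\qquad\phi(r)=\psi\big(G(r)^{1/a}\big).$$
In both cases we have proved
$$\int_0^\infty\big(\psi(U)-\phi\big)^2d(r^n)\lesssim\delta M,\qquad\int_{(-\infty,t_1)\setminus I'}\gamma\,dt\lesssim\delta.\tag{20}$$

### 5.4 The shape of the level sets

By (19), some $t_0\in[t_*-\eta/2,t_*]$ has $\varepsilon(e^{t_0})\lesssim\delta$. By (7) and Corollary 5, we can translate $u$ so that $\alpha(e^{t_0})^2\lesssim\delta$. Proposition 6, (7) and (19) then give $\alpha(e^{t_*})^2\lesssim\delta$.

For $t\in I'$, Proposition 6 reads
$$\alpha(e^t)\le\alpha(e^{t_*})+n\int_{t_*}^tj(e^s)\,ds\qquad(t\ge t_*),$$
$$e^t\alpha(e^t)\le2e^{t_*}\alpha(e^{t_*})+2n\int_t^{t_*}e^sj(e^s)\,ds\qquad(t\le t_*).$$
Apply Lemma 7 with $f=\gamma$ on the right of $t_*$, and with $f=e^{-2t}\gamma_1$ on the left. Using (7) and (19), we get $\int_{I'}\alpha(e^t)^2\gamma_1\,dt\lesssim\delta$.

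Now use Corollary 5 on $I'$. Outside $I'$, use $S\le2$ and (20). This yields
$$\int_{-\infty}^{t_1}S(e^{-t}E_{e^t})\,\gamma_1\,dt\lesssim\delta.\tag{21}$$

To convert (21) into an $L^2$ bound, we claim that for all $r_1,r_2>0$,
$$(\phi(r_1)-\phi(r_2))^2\lesssim\Big|\int_{r_1}^{r_2}\phi(r)|\phi'(r)|\min\{1,|r_1/r-1|\}\,dr\Big|.\tag{22}$$
Indeed, $\phi$ is nonincreasing and $|r\phi'|\le L\phi$. If necessary, shorten the interval between $r_1$ and $r_2$ from the right until $\phi$ drops by exactly a factor $2$ on it. This retains at least half of the total drop.

Let $r_0$ be the endpoint of the resulting interval on the side of $r_1$. The square of the retained drop is $2\int|\phi'|\,|\phi-\phi(r_0)|\,dr$. On that interval,
$$|\phi(r)-\phi(r_0)|\le2\phi(r)\min\{1,L|\log(r_1/r)|\}.$$
Since $\min\{1,|\log s|\}\le2\min\{1,|s-1|\}$, this proves (22).

Take $r_1=\|x\|$ and $r_2=\rho(x)$ in (22). If $r$ lies strictly between these values, then $x\in E_r\triangle rK$. Fubini's theorem, (11) and (21) give
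$$\int\big(\phi(\|x\|)-\phi(\rho)\big)^2dx\lesssim\int_0^\infty\phi|\phi'|\,r^nS(E_r/r)\,dr=\frac M{2n}\int_{-\infty}^{t_1}S(e^{-t}E_{e^t})\,\ell\gamma\,dt\lesssim\delta M .$$
Since $\rho$ and $\|x\|$ have the same distribution, this and (20) imply $\int(\psi(u)-\psi(v))^2\lesssim\delta M$.

Put
$$h=(u^{a/2}-v^{a/2})^2,\qquad\mathcal O=\{\max\{u,v\}^a\ge g_0\}.$$
On $\mathcal O$ we have $h\le4(\psi(u)-\psi(v))^2$. Therefore
$$\int_{\mathcal O}h\lesssim\delta M.\tag{23}$$

### 5.5 Tails and gradients

We now prove
$$\int h+\mathcal B(u|v)\lesssim\delta M.\tag{24}$$

Define
$$\Phi(s)=\frac Nas^a-\frac{N-n}bs^b,\qquad\Pi(s)=\omega\,\frac{s^{-a\kappa}-1}\kappa .$$
The function $\Pi$ is nonincreasing, and $\Pi(1)=0$. Direct computation gives
$$-\operatorname{div}Z_v=\Phi'(v),\qquad\Phi'(s)=s^{a-1}\big(n-\Pi(s)\big),\qquad\Phi''(s)=\tfrac aqs^{a-2}\big(n+q-\Pi(s)\big).\tag{25}$$
Integrating by parts,
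$$\mathcal B(u|v)=\frac{\mathcal I(u)-\mathcal I(v)}p-\int\Phi'(v)(u-v)=\Delta(u)+\int R,\qquad R:=\int_v^u\Phi''(s)(u-s)\,ds.\tag{26}$$
We will also use the elementary pointwise bounds
$$ch\le\int_v^us^{a-2}(u-s)\,ds=\frac{u^a-v^a-av^{a-1}(u-v)}{a(a-1)}\le Ch.\tag{27}$$

**Case 1: $\omega=0$ or $|\mu|\le1/n$.** By (8) and (18),
$$\frac{\Delta(u)}{\mathcal I(v)}\le\frac{e^{p\omega\mu}(1+\delta)^p-1}p+\frac\omega{n\kappa}\big(e^{-n\kappa\mu}-1\big)\lesssim\delta+\omega\mu^2,$$
because the terms linear in $\mu$ cancel. By (17), $\Delta(u)\lesssim\delta M$.

*Small values.* If $g_0>0$, then (9) gives
$$\Pi(g_0^{1/a})-(n+q)=\frac{q(n+q)}{q-\kappa L_0}\ge c .$$
By (25) and (27), $R\le-ch$ outside $\mathcal O$.

*Large values.* For $s\ge1$ and $\zeta=\frac an\log s$, split the following integral at $1/n$:
$$-\Pi(s)=n\omega\int_0^\zeta e^{-n\kappa r}dr\le3\omega+n^2\Gamma(\zeta).$$
Since $v\le1$, it follows that everywhere
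$$R\lesssim h+u^a\,\Gamma\big(\tfrac an\log_+u\big).$$

To bound the last term, let $\zeta=\frac an\log U(e^\tau)=z+\frac1n\log g\le z$. Suppose $\zeta>0$. Restricting the integral that defines $\Gamma(z)$ to $[z-\zeta,z]$ shows that $\Gamma(z)\ge g^\kappa\Gamma(\zeta)$. So (13), applied to the current $u$, gives
$$\int u^a\,\Gamma\big(\tfrac an\log_+u\big)\le M\int\Gamma(z)g^{-\kappa}\gamma\,dt\le\frac bn\Delta(u).$$
Combining these bounds with (23) and (26), we get $\mathcal B(u|v)+c\int_{\mathcal O^c}h\lesssim\delta M$. This proves (24).

**Case 2: $\omega>0$ and $|\mu|>1/n$.** By (17), $\omega\lesssim\delta$. For small $\delta_0$ we get $n<N\le2n$ and $N-n\lesssim\delta$. Then $\ell<qN=a'(N+q)\le L_0$. So $g_0=0$, and (23) already gives $\int h\lesssim\delta M$.

Since $b<a$ and $v\le1$, we have $\int u^b\ge\int\min\{u,v\}^a\ge M/2$. Also $\int v^b\le bM$. By (18), $\mu\le C$, and hence $\mathcal I(u)-\mathcal I(v)\lesssim\delta M$.

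By (26),
$$\mathcal B(u|v)\le\frac{\mathcal I(u)-\mathcal I(v)}p+N\int v^{a-1}(v-u)+(N-n)\int v^{b-1}u .$$
The middle term is $\lesssim\delta M$, by (27) and $\int u^a=\int v^a$.

For the last term put $f=v^{(b-1)a'}$, which decays like $\|x\|^{-Na'}$ with $Na'>n$. The identity $\int\operatorname{div}(fx)=0$, formula (9) and Hölder's inequality give
$$\frac1a\int f\le\Big(1-\frac n{Na'}\Big)\int f=\int v^{a\kappa}f=\int v^{a-1}f^{1/a}\le M^{1/a'}\Big(\int f\Big)^{1/a}.$$
Thus $\|v^{b-1}\|_{a'}\le aM^{1/a'}$, and so $\int v^{b-1}u\le aM$. Since $N-n\lesssim\delta$, estimate (24) follows.

### 5.6 Removing the restrictions

*Sign changes.* Let $u$ be simple, with $\int|u|^a=M$ and $\delta(u)\le\delta\le\delta_0$. Put $m_\pm=\int u_\pm^a/M$. We may assume $0<m_-\le\frac12$.

Normalize $|u|$ as in §5.2, and put $f_\pm(x)=u_\pm(m_\pm^{1/n}x)$, so that $\int f_\pm^a=M$. Apply (14) to $f_\pm$ with $\sigma=1-m_\pm^{q/n}$:
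$$\Delta(|u|)=\sum_\pm m_\pm\Big[\Delta(f_\pm)+\tfrac1p\big(m_\pm^{-p/n}-1\big)\mathcal I(f_\pm)\Big]\ge\frac{\mathcal I(v)}q\sum_\pm m_\pm\big(1-m_\pm^{q/n}\big).$$
Hence $m_-\lesssim\delta$. Now dilate and translate $u$ so that (24) holds for $|u|$. Then
$$\int\big(u^{\langle a/2\rangle}-v^{a/2}\big)^2\lesssim\delta M .$$
Moreover $\Phi'(v)\le nv^{a-1}$ by (25), so
$$\mathcal B(u|v)-\mathcal B\big(|u|\,\big|\,v\big)=2\int\Phi'(v)u_-\le2n\int_{\{u<0\}}\big(v^a+|u|^a\big)\lesssim\delta M .$$
After dividing by $M$, this gives the first term of Theorem 1. For the second term we need $\mathcal I(u)\gtrsim M$. Write
$$\mathcal B(u|w)=\tfrac1p\mathcal I(u)+\tfrac1q\mathcal I(w)-\int Z_w\cdot\nabla u,\qquad\Big|\int Z_w\cdot\nabla u\Big|\le\mathcal I(u)^{1/p}\mathcal I(w)^{1/q}.\tag{28}$$
Since $\mathcal B(u|v)\lesssim\delta\,\mathcal I(v)$, this forces $\mathcal I(u)\ge\mathcal I(v)/2\gtrsim M$ for small $\delta_0$. Theorem 1 is thus proved for simple $u$ of small deficit when $\kappa\ne0$.

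*Limits.* Let $u$ be admissible with $\delta(u)<\delta_0$, and approximate it by simple functions. For small $\delta_0$, the corresponding optimizers $w_i$ eventually satisfy $\||u|^a-|w_i|^a\|_1\le1$. So their centres and scales stay in a compact set. By (28), the estimate passes to a subsequential limit with the same constant.

For $\kappa=0$, first fix a simple $u$ and let $a\downarrow p$. The deficits and the optimizers converge, and our constants are uniform, so the same limiting argument applies. Then approximate a general $u$ as before.

*Large deficit.* If $\delta(u)\ge\delta_0$, choose $w\in\mathcal M$ with $\mathcal I(w)\le\mathcal I(u)$. This is possible by dilation if $\omega>0$, and is automatic if $\omega=0$. By (28), the expression in Theorem 1 is at most $6\lesssim\delta(u)$. ∎

## 6. Proof of Corollary 2

The inequality in part 1 follows from Theorem 1 and
$$\big\||u|^a-|w|^a\big\|_1\le2\big\||u|^{a/2}-|w|^{a/2}\big\|_2 .$$

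For optimality, let $u_s^a=(G+s\chi)(\|x\|)/M$. Here $\chi\ne0$ is smooth, compactly supported in $\{r>0:G(r)>0\}$, and satisfies $\int\chi\,d(r^n)=0$. The deficit is smooth in $s$ and minimal at $s=0$, so $\delta(u_s)=O(s^2)$.

For small $s$ the profile of $u_s$ is nonincreasing. Rearrangement is an $L^1$ contraction, so only optimizers centred at $0$ need be considered. Their densities form a differentiable curve in $L^1$. Its tangent at $G/M$ is proportional to $nG+rG'$, which is not a multiple of $\chi$. Hence the distance is at least a constant times $|s|$, and the exponent $2$ cannot be lowered.

For part 2, use the standard bound (see [FZ, ZZ])
$$\mathcal B(u|w)\ge c_p\int(|\nabla u|+|\nabla w|)^{p-2}|\nabla u-\nabla w|^2 .$$
Put $D=\|\nabla u-\nabla w\|_p/\|\nabla u\|_p$. For $p\ge2$, the bound gives $D^p\le C\,\mathcal B(u|w)/\mathcal I(u)$. For $p<2$, Hölder's inequality gives
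$$D^2(2+D)^{p-2}\le C\,\mathcal B(u|w)/\mathcal I(u).$$
The left side is increasing in $D$, and $\inf_wD\le2$. In both cases Theorem 1 gives the claim. ∎
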